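\documentclass{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{mle}{Main Lemma}[section]
\newtheorem{thm}{Theorem}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\HH}{\mathbb{H}}

\begin{document}
\title[Universality for very smooth multimodal maps]{Universality for very smooth multimodal maps: bounded combinatorics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove exponential convergence of renormalization for multimodal maps with bounded combinatorics when every criticality is either an even integer or a real number $\geq 1000$, and at least one is of the second kind. The periodic points of renormalization are unique and hyperbolic. The threshold depends neither on the combinatorics nor on the number of critical points, and quadratic critical points are allowed. So the result covers every case with a non-even criticality that can occur for a $C^{1000}$ map with power law turning points.
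\end{abstract}

\maketitle

\section{Introduction}

\textbf{Renormalization.} Let $I=[-1,1]$. A \textbf{map of type $b$}, with criticalities $\ell_1,\dots,\ell_b>1$, is a tuple $f=(U_1,\dots,U_b)$ of decreasing $C^3$ embeddings $U_j\colon I\to\mathbb{R}$ with $U_j(-1)=1$ and $U_j(1)\le 0$. It acts on $b$ copies of $I$ by
$$f(x,j)=\big(U_j^{-1}(|x|^{\ell_j}),\,j+1\big),\qquad j\in\mathbb{Z}/b .$$
Thus $f^b$ is a composition of $b$ unimodal maps. The map $f$ is renormalizable with period $p\ge2$ if there is a \textbf{cycle} of closed intervals $J_i$, $i\in\mathbb{Z}/pb$, such that
\begin{itemize}
\item The interiors of the $J_i$ are disjoint.
\item $f(J_i)\subset J_{i+1}$ and $f(\partial J_i)\subset\partial J_{i+1}$.
\item Each critical point $(0,j)$ is interior to some $J_i$, called a critical interval.
\end{itemize}
A critical interval is symmetric and has one periodic endpoint. Rescale it linearly to $I$, sending this endpoint to $-1$. The passages from each critical interval to the next one form a new map $Rf$ of type $b$, whose critical points are listed in the order of visit, beginning with the first. The \textbf{combinatorial type} records the order of the $J_i$ and which of them are critical. If $Rf,R^2f,\dots$ are all defined, with bounded periods, then $f$ has \textbf{bounded combinatorics}.

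Call a criticality \textbf{large} if it is at least $1000$. A vector of criticalities is \textbf{admissible} if each entry is large or an even integer, and some entry is large. We will prove

\begin{thm}[Universality]\label{univ}
Let $f$ and $g$ be infinitely renormalizable maps of type $b$, with the same admissible criticalities and the same bounded combinatorics. Then there are $C>0$ and $\lambda<1$ such that
$$\|R^nf-R^ng\|_{C^1}\le C\lambda^n .$$
\end{thm}

\begin{thm}[Hyperbolicity]\label{hyp}
A periodic point of $R$ with admissible criticalities is determined by its criticalities and its combinatorics. It is a hyperbolic periodic point of the compact analytic operator of lemma \ref{op}.
\end{thm}

Consider an infinitely renormalizable $C^3$ interval map which has the form $\mathrm{const}\pm|\psi(x)|^{\ell}$ near each critical point, with $\psi$ a $C^3$ local diffeomorphism. In the coordinates $\psi$, its deep renormalizations are maps of type $b$. If the map is $C^{1000}$, Taylor's formula forces each $\ell<1000$ to be an even integer. Hence either Theorem \ref{univ} applies, or all the criticalities involved are even, which is the setting of the holomorphic theory.

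That theory is due to Sullivan \cite{S}, McMullen \cite{Mc} and Lyubich \cite{L} for unimodal maps. For multimodal maps, Smania proved complex bounds \cite{Sm1} and, for quadratic critical points, convergence \cite{Sm2} and hyperbolicity \cite{Sm3}. For other criticalities there are no polynomial-like extensions. In the unimodal case, periodic points of renormalization exist for all $\ell>1$ (Epstein \cite{E}, Martens \cite{Ma}). The published results on their hyperbolicity are perturbative: Collet, Eckmann and Lanford \cite{CEL} treat period doubling with $\ell$ near $1$, and Cruz and Smania \cite{CS} and Gorbovickis and Yampolsky \cite{GY} treat $\ell$ near an even integer, with a fixed bound on the periods. The related problem of monotonicity for $|x|^\ell+c$ was studied for large $\ell$ by Levin, Shen and van Strien \cite{LSS} and recently solved for all $\ell>1$ by Smania \cite{Sm4}.

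We use an infinitesimal form of Sullivan's pullback argument on McMullen's towers. If $\ell$ is not even, the pullbacks of a vector field by $z^\ell$ and $(-z)^\ell$ do not match, and one has to interpolate in a sector. The interpolation may increase the supremum of the Beltrami coefficient, and a quadratic critical point gains nothing that could pay for this. So we replace the supremum by quadratic means against a class of weights. Univalent pullbacks preserve this class exactly, so even critical points cost nothing. At a large critical point, a suitable interpolation decreases these means (Main Lemma \ref{main}). We deduce that the derivative of $R$ has no bounded orbits, and then move the criticalities to even integers, where \cite{Sm1} applies.

Universality is expected for a much larger range of criticalities. We do not reach non-even criticalities below $1000$, and we do not compute the unstable dimension in Theorem \ref{hyp}.

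\section{Real Bounds}

Fix $b$, a bound for the periods, and a compact set of admissible vectors which is invariant under permutations. Constants may depend on these data. Let $\mathcal{E}_\delta$ be the compact set of maps for which each $U_j$ extends univalently to $(\mathbb{C}\setminus\mathbb{R})\cup(-1-\delta,1+\delta)$ and $\delta\le -U_j(1)\le1/\delta$. Such a $U_j$ sends each half-plane into a half-plane. By the Schwarz lemma it sends a Poincar\'e neighborhood of an interval into the Poincar\'e neighborhood of the image with the same angle \cite{MS}.

\begin{lem}[Real bounds]\label{rb}
There is $\delta>0$ with the following property. If $f$ is infinitely renormalizable, then for large $n$ the intervals of the cycle of $R^nf$ have length at least $\delta$, and there are $F_n\in\mathcal{E}_\delta$ such that $\|R^nf-F_n\|_{C^1}$ tends to zero exponentially fast.
\end{lem}

This is a standard result, valid for non-flat critical points of any order. By \cite[Section 3]{Sm1}, consecutive levels are commensurable, each critical value cuts its interval into commensurable parts, and the monotone parts have definite extensions whose orbits have exponentially small total length. At deep levels the constants do not depend on $f$; see \cite[Section VI.2]{MS} and \cite{SV}. To get $F_n$, write the components of $R^nf$ as compositions of roots and restrictions of the $U_j$, and replace each restriction by an affine map. The error is bounded by a multiple of that total length.

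\begin{defi}
A \textbf{tower} is a sequence $f_n\in\mathcal{E}_\delta$, $n\in\mathbb{Z}$, with $f_{n+1}=Rf_n$, whose cycles consist of intervals of length at least $\delta$. We call $n$ the level.
\end{defi}

Here $\delta$ may be any number not larger than the one in lemma \ref{rb}. The set of towers is compact in the product topology and invariant under the shift.

In a tower, the cycles avoid $\partial I$, because $p\ge2$. By compactness the critical intervals shrink exponentially from level to level. Hence the critical points are recurrent and not periodic, and the image of each copy of $I$ contains $[-1,0]$. The Schwarzian derivative is negative, so by Singer's theorem all periodic points are repelling (for the point $-1$, use the previous level). There are no wandering intervals \cite{MS}. So every interval has an iterate which contains a deep critical interval. In particular, \emph{the preperiodic points are dense, and so are the preimages of each critical point}.

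Let $\mathcal{B}$ be the affine Banach space of tuples $(U_j)$ of bounded holomorphic functions on $\{|z|<1+\eta\}$, real on the real line, with $U_j(-1)=1$.

\begin{lem}\label{op}
If $\eta$ is small, $R$ extends to a neighborhood of definite size in $\mathcal{B}$ of each map of each tower. The extension is analytic in the map and in the criticalities, with uniform bounds, and its derivative is compact.
\end{lem}

\begin{proof}
The endpoints of the cycle land on a repelling periodic orbit without meeting critical points. So they move analytically, and the cycle persists. A component of $Rf$ is a composition of boundedly many linear maps, roots and maps $U_j$. Apply it, factor by factor, to $[-1-2\eta,1+2\eta]$. For small $\eta$, each $U_j$ is applied to a subinterval of $I$ and each root to an interval at a definite distance from $0$. By the Schwarz lemma, the successive images of $\{|z|\le1+2\eta\}$ lie in the round discs over these intervals. So the composition is still defined and bounded on this disc after a small complex perturbation of the data. Restriction to the smaller disc is compact.
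\end{proof}

A \textbf{move} is either an application of some $f_n$, or the rescaling of a critical interval of the cycle of $f_n$, which leads to level $n+1$.

\begin{lem}[Expanding charts]\label{chart}
There is $r>0$ with the following property. For each tower, each level and each point $x\in I$, there is a composition $\Phi$ of a bounded number of moves which is univalent on $D(x,r)$, with $\Phi(x)\in I$ and $|\Phi'|\ge2$. In $\Phi$, the maps $f_n$ are applied only at a definite distance from the critical points.
\end{lem}

\begin{proof}
By compactness it is enough to find, for each tower and each $x$, a composition with $|\Phi'(x)|>2$ in which only interior points of critical intervals are rescaled. Iterate $x$ until it enters the interior of a critical interval, rescale, and repeat. If at some level the orbit never enters, its derivative grows exponentially, by Ma\~n\'e's theorem \cite[Section III.5]{MS}.

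Otherwise we get the rescaled first entry maps to all deeper levels. Each one sends an interval around $x$ diffeomorphically onto $I$. Its inverse extends to a definite neighborhood of $I$, since by compactness the postcritical set stays at a definite distance from the endpoints of the cycle. The domains shrink to $x$, because the critical intervals shrink and no interval has all its iterates monotone. By the Koebe lemma the derivatives at $x$ tend to infinity.
\end{proof}

\section{Vector Fields}

Fix a tower and a \textbf{bounded tangent orbit}: a bounded sequence $w_n$, $n\in\mathbb{Z}$, of tangent vectors to $\mathcal{B}$ with $w_{n+1}=DR(f_n)w_n$. The criticalities are not varied. Our aim is to show that $w_n=0$.

A preperiodic point $x$ of $f_n$ has a continuation for $f_n+\epsilon w_n$. Let $\alpha_n(x)$ be its velocity at $\epsilon=0$. If $\Phi$ is a composition of moves from level $n$ to level $n'$, and $\dot\Phi$ is its derivative in $\epsilon$, then
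\begin{equation}\label{coc}
\alpha_{n'}(\Phi(x))=\Phi'(x)\alpha_n(x)+\dot\Phi(x).
\end{equation}
Using level $n-1$, the field $\alpha_n$ and this identity extend to a definite neighborhood of $I$. A continuous function is \textbf{Zygmund} if on each interval $[x,z]$ it differs by $O(z-x)$ from its affine interpolation.

\begin{lem}\label{zyg}
The $\alpha_n$ extend to Zygmund functions on $I$. They and their Zygmund constants are bounded by $C\sup_k\|w_k\|$.
\end{lem}

\begin{proof}
Assume $\sup\|w_k\|=1$. For the charts of lemma \ref{chart}, $\dot\Phi$ is holomorphic and uniformly bounded. The orbit of a preperiodic point under successive charts is finite. At a point of this orbit where $|\alpha|$ is largest, (\ref{coc}) gives $|\alpha|\le|\alpha|/2+C$. So the $\alpha_n$ are uniformly bounded.

For preperiodic $x,z$ with $s=|z-x|$, let $\Delta(x,z)=|\alpha(z)-\alpha(x)|/s$. Let $sZ(x,z)$ be the supremum of the deviation of $\alpha$ from its affine interpolation between $x$ and $z$. If $s$ is small and $\Phi$ is the chart at $x$, (\ref{coc}) gives
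\begin{align*}
\Delta(x,z)&\le(1+Cs)\Delta(\Phi x,\Phi z)+C,\\
Z(x,z)&\le(1+Cs)Z(\Phi x,\Phi z)+Cs\,(1+\Delta(\Phi x,\Phi z)).
\end{align*}
Iterate until the interval has definite length. The length at least doubles at each step. So $\Delta=O(\log 1/s)$, which gives the continuous extension, and then $Z=O(1)$.
\end{proof}

Each critical point $c$ is present at all levels. Gluing the corresponding copies of $I$ by the rescalings, we get a line, the \textbf{source line} of $c$. In the same way the intervals $U_j(I)$, which carry the variable $X=|x|^{\ell_c}$, glue to the \textbf{target line} of $c$. On both lines, the coordinates of different levels differ by linear maps.

Let $c^+$ be the critical point which follows $c$ at level $n$, and let $U_{n,c}$ and $w_{n,c}$ be the components of $f_n$ and $w_n$ which belong to $c$. Thus $U_{n,c}$ goes from the source line of $c^+$ to the target line of $c$. In the coordinates of level $n$, write $\alpha_c$ for the field $\alpha_n$ around $c$, and define $v_c$ on $U_{n,c}(I)$ by
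\begin{equation}\label{eq1}
v_c\circ U_{n,c}=U_{n,c}'\,\alpha_{c^+}+w_{n,c}.
\end{equation}
This is again a velocity of continuations. It vanishes at $0$ and $1$, and (\ref{coc}) gives
\begin{equation}\label{eq2}
v_c(|x|^{\ell_c})=\ell_c|x|^{\ell_c}\,\alpha_c(x)/x .
\end{equation}
A change of level alters $\alpha_c$ and $v_c$ by linear fields. So, \emph{modulo linear fields, $\alpha_c$ and $v_c$ are Zygmund fields on the whole source and target lines}.

\section{Weighted Pullbacks}

We complexify these lines. All objects are symmetric under conjugation, so we identify the lower half-plane with the upper half-plane $\HH$, and ``univalent'' includes anticonformal. Let $d$ be the distance of the metric $|dz|/\Im z$.

A coefficient $\mu\in L^\infty(\HH)$ \textbf{represents} a real field $v$ if $\mu=\bar\partial V$, where $V$ is continuous on $\overline{\HH}$, equals $v$ on $\mathbb{R}$, and is $O(|z|\log|z|)$ at infinity. We use the following classical facts \cite{GL}.
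\begin{itemize}
\item Every Zygmund field has a representative. If $v(0)=v(1)=0$, then $|V(z)|\le C\|\mu\|_\infty|z|(1+|\log|z||)$.
\item Two bounded coefficients represent the same fields if and only if their difference is \textbf{trivial}, that is, has zero integral against every integrable holomorphic function $q$ on $\HH$. By density it suffices to test those with $|q|\le\nu_0$, where $\nu_0(z)=|z+i|^{-4}$.
\end{itemize}

\begin{defi}
A \textbf{weight} is an area density $\nu\ge0$ on $\HH$ such that the function $s=(\Im z)^2\nu$ satisfies
$$s(z)\le e^{4d(z,z')}s(z')\quad\text{for all } z,z'\in\HH.$$
We write $\nu(A)$ for its integral over $A$.
\end{defi}

The density $\nu_0$ is a weight, and so is any convergent sum of weights.

\begin{lem}\label{pick}
If $\nu$ is a weight and $g\colon\HH\to\HH$ is univalent, then $g^*\nu=(\nu\circ g)|g'|^2$ is a weight.
\end{lem}

\begin{proof}
Let $D\le1$ be the hyperbolic norm of $g'$. The new function $s$ is $(s\circ g)D^2$. For a univalent self-map $a_1z+a_2z^2+\cdots$ of the unit disc, Pick's inequality says that $|a_2|\le2|a_1|(1-|a_1|)$ \cite{P}. This means that the hyperbolic gradient of $\log D$ is at most $2(1-D)$. So the gradient of $\log((s\circ g)D^2)$ is at most $4D+4(1-D)=4$.
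\end{proof}

We divide each source half-plane into sectors. If $\ell$ is not large, it is even, and the \textbf{sheets} are the $\ell$ consecutive sectors of opening $\pi/\ell$. If $\ell$ is large, put $k=\lceil\ell/4\rceil$ and define the \textbf{gap}
$$\Gamma=\{k\pi/\ell<\arg z<\pi-k\pi/\ell\}.$$
The sheets are then the $k$ sectors of opening $\pi/\ell$ on each side of $\Gamma$. The \textbf{power map}, which is $z^\ell$ on the right and $(-z)^\ell$ on the left, sends each sheet univalently onto the target half-plane.

On the target half-plane we use the coordinate $\zeta=x+iy=\log X$, $0<y<\pi$. We denote by $m(\zeta)$ the expression of $\mu$ in this coordinate, and put
$$\beta(x)=\frac1\pi\int_0^\pi\Re m(x+iy)\,dy .$$

\begin{mle}[Filling the gap]\label{main}
Let $\ell\ge1000$. Suppose that $\mu$ represents $v$, that $v(0)=0$, and that $\alpha$ is related to $v$ by (\ref{eq2}). Then $\alpha$ has a representative $\tilde\mu$ which is the pullback of $\mu$ on every sheet and has the following property. For each weight $\nu$ with $0<\nu(\Gamma)<\infty$ there is a weight $\nu'$, which depends only on $\nu$ and $\ell$, such that
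\begin{itemize}
\item $\nu'(\HH)=\nu(\Gamma)$.
\item In the coordinate $\zeta$, the logarithm of the density $\nu'$ is $\frac1{50}$-Lipschitz.
\item $\displaystyle\int_\Gamma|\tilde\mu|^2\nu\le\int|m|^2\nu'-\frac13\int|m-\beta|^2\nu'$.
\end{itemize}
\end{mle}

\begin{proof}
Write $V(X)=Xu(\log X)$, with $u=A+iB$. Then $u$ is real for $y=0,\pi$, and reflection extends it to a $2\pi i$-periodic function of at most linear growth. We have
$$2m=2\bar\partial u=(A_x-B_y)+i(A_y+B_x).$$
The mean $u_0(x)$ of $u$ over a period is real, and $u_0'=2\beta$. Put
$$\sigma(x)^2=\int_0^\pi|m-\beta|^2dy=\int_0^\pi|m|^2dy-\pi\beta^2 .$$
By Liouville's theorem, $u-u_0$ is the convolution on the cylinder of $m-\beta$ with $\frac1{2\pi}(\coth(\zeta/2)-\operatorname{sgn}x)$. The Cauchy--Schwarz inequality in $y$ gives
\begin{equation}\label{conv}
\sup_y|u-u_0|\le\kappa*\sigma,\qquad \kappa(x)=\frac{2}{\sqrt{\pi(e^{2|x|}-1)}},\qquad\int\kappa=2\sqrt\pi .
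\end{equation}

\emph{The extension.} On the source half-plane use the coordinate $\zeta=\ell\log z$, $0<y<\ell\pi$, and put $\tilde V(z)=z\tilde u(\zeta)/\ell$. We define $\tilde u$ for $y\le\ell\pi/2$ and reflect it in the middle line. Let $y_0=k\pi$. Put $\tilde u=u$ for $y\le y_0$ and $\tilde u=u_0$ for $y\ge y_0+2\pi$. In the layer between these lines put
$$\tilde u=u_0+\theta\,(u-u_0)+\frac{i}{2\pi}\int_{y_0}^yB\,dy,\qquad\theta=1-\frac{y-y_0}{2\pi}.$$
This is continuous, because $B$ has mean zero over a period. Differentiating, and using $B_x=2\Im m-A_y$, we find
\begin{equation}\label{mt}
\tilde m=\bar\partial\tilde u=\theta m+(1-\theta)\beta+i\tau,
\end{equation}
where
$$4\pi\tau=(A-u_0)(x,y_0)-2(A-u_0)(x,y)+2\int_{y_0}^y\Im m\,dy .$$
Above the layer, (\ref{mt}) holds with $\theta=\tau=0$. The integral term in $\tilde u$ was chosen to make $\tau$ real, so that the error is orthogonal to $\beta$. Since $\Im m$ is odd about $y_0+\pi$,
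\begin{equation}\label{tau}
4\pi|\tau|\le3\,\kappa*\sigma+2\sqrt\pi\,\sigma .
\end{equation}
In particular $\tilde\mu$ is bounded, and it represents $\alpha$.

\emph{The weight.} We treat the half $y_0<y<\ell\pi/2$ of the gap. The other half is similar, and $\nu'$ is the sum of the two results. In the coordinate $\zeta$, with $\omega=\arg z\in[\pi/4,\pi/2]$, the definition of weight gives
$$|\nabla\log\nu|\le\frac{4+2\cos\omega}{\ell\sin\omega}\le\gamma:=\frac8\ell\le0.008 .$$
Let $\rho(x)=\frac1\pi\int_{y_0}^{\ell\pi/2}(1-\theta)\nu\,dy$. Then $\log\rho$ is $\gamma$-Lipschitz. The region above the layer has height at least $\ell\pi/4-3\pi\ge6/\gamma$. So at every point of the layer
\begin{equation}\label{37}
\rho(x)\ge\frac{e^{-2\pi\gamma}(1-e^{-6})}{\pi\gamma}\,\nu(x,y)\ge37\,\nu(x,y).
\end{equation}
The reflections fold the layer twice onto the strip $0<y<\pi$. Let $\nu'$ be $\rho$ plus the image of $\theta\nu$ under this folding. Its integral is the mass of the half gap. By (\ref{37}), $\rho\le\nu'\le\frac{39}{37}\rho$ and
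$$|\nabla\log\nu'|\le\gamma+\frac1{37\pi}\le\frac1{50}.$$
The hyperbolic gradient of $\log(\nu'\sin^2y)$ is then less than $3$, so $\nu'$ is a weight.

\emph{The inequality.} By (\ref{mt}) and convexity,
$$|\tilde m|^2\le\theta|m|^2+(1-\theta)\beta^2+\big[(\Im m)^2+2\tau^2\big],$$
where the bracket is present only in the layer. The integral of the first two terms against $\nu$ equals $\int|m|^2\nu'-\int\sigma^2\rho\,dx$. Convolution with $\kappa$ has norm at most $\int\kappa\, e^{\gamma|x|/2}\le3.6$ on $L^2(\rho\,dx)$. So (\ref{tau}) gives $\int\tau^2\rho\,dx\le1.44\int\sigma^2\rho\,dx$ for each $y$. By (\ref{37}), the integral of the bracket against $\nu$ is at most
$$\frac{2+4\pi\cdot1.44}{37}\int\sigma^2\rho\,dx\le\frac{21}{37}\int\sigma^2\rho\,dx .$$
Finally, $\frac{16}{37}\rho\ge\frac13\nu'$.
\end{proof}

If $\ell$ is not large, we let $\tilde V$ and $\tilde\mu$ be the pullbacks of $V$ and $\mu$ by $z^\ell$.

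\section{Absorption}

Fix a level $n$ and a point $z$ in the target half-plane of $c$. If $z=U_{n,c}(z')$ with $z'$ in a sheet of $c^+$, let $G(z)$ be the image of $z'$ by the power map. If $z'$ is in the gap of $c^+$, we say that $z$ is \textbf{absorbed} at $z'$. In all other cases the orbit just stops. Let $\mathcal{A}_n$ be the set of points whose $G$-orbit is absorbed, and let $a(z)$ be the point where this happens.

Each $U_{n+1,c}$ is a composition of maps of level $n$ and of roots with values in the two sheets adjacent to $\mathbb{R}$. Hence $\mathcal{A}_{n+1}\subset\mathcal{A}_n$, and $a(z)$ does not depend on $n$. The set $\mathcal{A}=\bigcup_n\mathcal{A}_n$ is a disjoint union of sets $g(\Gamma)$, where $g\colon\HH\to\HH$ is univalent and $a=g^{-1}$ on $g(\Gamma)$.

\begin{lem}\label{por}
There is $C$ such that, for every $n$, in the coordinates of level $n$:
\begin{enumerate}
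\item Each target half-plane contains a hyperbolic disc of radius $1/C$, within distance $C$ of $i$, whose points are absorbed in at most $C$ steps with $|a|\ge1/C$.
\item Each $z$ with $\Re z\in U_{n,c}(I)$ and $\Im z\le1$ is within hyperbolic distance $C$ of a hyperbolic disc of radius $1/C$ contained in $\mathcal{A}_n$.
\end{enumerate}
\end{lem}

\begin{proof}
Any disc centered on $I$ contains a real point whose orbit hits a large critical point. Up to the first such hit, the iterate is holomorphic near this point, hence open. So the disc contains a small non-real disc which follows sheets and then falls compactly inside a gap. This persists for nearby towers. By compactness, if the first disc has definite radius, then the second has definite radius and height, the number of steps is bounded, and $|a|$ is bounded below. Applying $U_{n,c}$ gives (1).

For a small disc centered on $I$, apply the charts of lemma \ref{chart} until it has a definite small size. The distortion is bounded, and the power maps are applied only in sheets adjacent to $\mathbb{R}$. Pull back the absorbed disc found above, and apply $U_{n,c}$. This gives (2).
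\end{proof}

\begin{lem}[The gaps determine the fields]\label{rep}
Choose a representative $\mu_c$ of each $v_c$. Let $\mu^\sharp=a^*\tilde\mu$ on $\mathcal{A}$, and $\mu^\sharp=0$ elsewhere. Then the restriction of $\mu^\sharp$ to the target half-plane of $c$ represents $v_c$.
\end{lem}

\begin{proof}
Fix a target half-plane and a holomorphic $q$ on it with $|q|\le\nu_0$, in the coordinate of level $0$. We must show that $\int q(\mu^\sharp-\mu)=0$. We work in the coordinates of a level $n$, which will tend to $-\infty$. Constants do not depend on $n$.

The point $-1$ is repelling and the critical values are interior. So we can shorten the copies of $I$ slightly, in such a way that each is mapped into the interior of the next. Transporting them by the maps $U_{n,c}$, we get closed intervals $T_c\subset\operatorname{int}U_{n,c}(I)$ with the same property. Choose closed intervals $T_c'\subset\operatorname{int}T_c$ whose interiors contain these images. In particular $0\in\operatorname{int}T'_c$. For small constants $h'\ll h$, let $Q$, $Q'$ and $K$ be the unions over $c$ of the rectangles
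$$T_c\times[0,h],\qquad T'_c\times[0,h/2],\qquad T_c\times[h',h].$$
Then almost every point of $Q\setminus K$ is either absorbed or sent by $G$ into $Q'$. Let $\chi$ be a smooth cutoff, supported in $Q$ and equal to $1$ near $Q'$.

On $Q$ consider the field
$$S=(U_{n,c})_*\tilde V_{c^+}+w_{n,c}\circ U_{n,c}^{-1}-V_c .$$
It is uniformly bounded, and by (\ref{eq1}) it vanishes on the real line. Hence
$$\psi=\bar\partial(\chi S)=\chi\,(U_*\tilde\mu-\mu)+S\,\bar\partial\chi$$
is trivial. The inverse branches of $G^t$ are univalent on all of $\HH$. So $\Psi_N=\sum_{t<N}(G^t)^*\psi$ is trivial too, where a term is zero wherever $G^t$ is undefined.

Let $e(z)$ be the number of visits of the orbit of $z$ to $K$. Suppose that $z\in Q'$, that $e(z)=0$ and that the orbit is absorbed before time $N$. Then $\chi=1$ along the orbit, and the sum telescopes to $\Psi_N=\mu^\sharp-\mu$. In general, an orbit can pass from $Q$ to the complement of $Q'$ only from a point of $K$. So it makes at most $e+1$ stays in $Q$, and at most $2e+1$ visits to $Q\setminus Q'$. Summation by parts gives $|\Psi_N|\le C(1+e)$. Let $\nu_t$ be the image of $\nu_0$ under $G^t$. We conclude that
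\begin{equation}\label{three}
\Big|\int q(\mu^\sharp-\mu)\Big|\le C\Big(\nu_0(\HH\setminus Q')+\sum_{t\ge0}\nu_t(K)+\nu_N(Q)\Big).
\end{equation}

By lemma \ref{pick}, $\nu_t$ is a weight on each half-plane. So lemma \ref{por}(2) and a covering with bounded overlap give $\nu_N(Q)\le C\nu_N(\mathcal{A}_n)$. Here $\nu_N(\mathcal{A}_n)$ is the mass absorbed at times $\ge N$, and it tends to zero as $N\to\infty$. In the same way, $\nu_t(K)$ is bounded by a multiple of the $\nu_t$-mass of the discs of lemma \ref{por}(1). An orbit visits these discs a bounded number of times. Therefore
$$\sum_t\nu_t(K)\le C\nu_0\{z\in\mathcal{A}\colon|a(z)|\ge1/C\text{ in the coordinates of level }n\}.$$
Since $a$ does not depend on $n$, this tends to zero as $n\to-\infty$. So does the first term of (\ref{three}), because the rectangles $Q'$ exhaust the half-planes.
\end{proof}

\section{Universality}

\begin{lem}[Infinitesimal rigidity]\label{rig}
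Every bounded tangent orbit is zero.
\end{lem}

\begin{proof}
For a large critical point $c$ and a weight $\nu$ of finite mass, put
$$E_c(\nu)=\inf\Big\{\int|\mu|^2\nu\colon\mu\text{ represents }v_c\Big\}.$$
Let $E$ be the supremum of $E_c(\nu)$ over large $c$ and weights of mass $1$. It is finite by lemma \ref{zyg}. We claim that $E=0$. Assume that $E>0$.

\emph{Step 1: almost no loss.} Given a small $\epsilon$, choose $c_0$ and $\nu$ of mass $1$ with $E_{c_0}(\nu)\ge E-\epsilon$. By lemma \ref{pick}, the image of $\nu$ under $a$ is the restriction of a weight on each gap. The Main Lemma gives weights $\nu'_c$, for large $c$, with total mass at most $1$; we discard those which vanish. Choose representatives with $\sum_c\int|m_c|^2\nu_c'\le\sum_cE_c(\nu'_c)+\epsilon\le E+\epsilon$. By lemma \ref{rep} and the Main Lemma,
$$E-\epsilon\le\int|\mu^\sharp|^2\nu\le\sum_c\int|m_c|^2\nu_c'-\frac13\sum_c\int|m_c-\beta_c|^2\nu_c' .$$
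So the first sum is at least $E/2$ and the second is at most $6\epsilon$.

Let $m_c^*$ be the element of least norm in the $L^2(\nu'_c)$-closure of the affine set of representatives of $v_c$. Then $\sum_c\int|m_c-m_c^*|^2\nu'_c\le\epsilon$. Moreover $m_c^*$ is orthogonal to $\bar\partial\varphi$ for every test function $\varphi$. By Weyl's lemma, $q_c=\nu_c'\overline{m_c^*}$ is holomorphic in the strip.

\emph{Step 2: a limit.} Let $M_j$, $H_j$ and $D_j$ be the integrals against $\nu'_c$, over $\{j\le x\le j+1\}$, of
$$1,\qquad|m_c|^2,\qquad|m_c-\beta_c|^2+|m_c-m_c^*|^2 .$$
If $C$ is large enough, depending only on $E$, there are $c$ and $j$ with
$$\sum_k\frac{M_k+D_k/\epsilon}{(1+|k-j|)^2}\le CH_j ,$$
as we see by summing both sides over $c$ and $j$. Translate so that $j=0$. This is a dilation of the target line, and up to a bounded factor it is a shift of the tower. Divide $\nu'_c$ by $M_0$, and divide all fields and $w$ by $\Lambda=(H_0/M_0)^{1/2}\ge C^{-1/2}$. Now
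$$M_0=H_0=1,\qquad D_k\le C\epsilon(1+|k|)^2,\qquad M_k\le C\Lambda^2(1+|k|)^2 .$$

Let $\epsilon\to0$. Along a subsequence, the shifted towers, the $w_n$ and the fields $\alpha$, $v$ converge locally uniformly, and the limits satisfy (\ref{eq1}) and (\ref{eq2}). The densities $\nu'_c$ converge to a positive function $\nu_\infty$ with Lipschitz logarithm. The functions $q_c$ are bounded in $L^2$ on $\{0\le x\le1\}$, and $\Im q_c\to0$ in $L^2_{loc}$, because $\beta_c$ is real. So we may assume that $q_c$ tends to a real constant $q_\infty$ inside the strip. Since $D_k\to0$, both $\beta_c$ and $m_c$ converge in $L^2$, on bounded parts of the strip, to
$$\beta_\infty(x)=q_\infty/\nu_\infty(x,\pi/2).$$
Since $H_0=1$, we have $q_\infty\ne0$. The integral of $\sigma^2$ over $[k,k+1]$ is at most $C\epsilon(1+|k|)^2e^{|k|/50}$. So (\ref{conv}) shows that $u-u_0\to0$ in $L^2_{loc}$ on both boundary lines. Therefore the limit field is
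$$v_c(X)=X\,u_\infty(\log|X|),\qquad u_\infty'=2\beta_\infty .$$
It is not linear, so $\Lambda$ does not tend to infinity. Hence $\nu_\infty=O((1+|x|)^2)$, and
\begin{equation}\label{low}
u_\infty'\text{ has constant sign},\qquad|u'_\infty(x)|\ge C^{-1}(1+|x|)^{-2}.
\end{equation}

\emph{Step 3: a contradiction.} The limit field $v_c$ has a locally Lipschitz derivative outside $0$. Choose a point $X\ne0$ of the target line whose orbit, at level $0$ of the limit tower, reaches the critical point $c$. Consider the property that a field is affine up to an error $O(s^{1+\eta})$ at distance $s$ on one side of a point, for some $\eta>0$. It holds at $X$. By (\ref{eq1}) and (\ref{eq2}) it passes from each point to its image; at a critical point, $\eta$ is divided by the criticality. So it holds for $v_c$ on the right of $0$. This says that $u_\infty(x)$ converges exponentially fast as $x\to-\infty$, which contradicts (\ref{low}). The claim is proved.

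\emph{Step 4: conclusion.} For large $c$ we have $E_c(\nu_0)=0$. By the Cauchy--Schwarz inequality the representatives of $v_c$ are trivial, so $v_c$ is linear. Suppose that some other $v_c$ is not linear. Then we can choose such a $c$ for which $v_{c^+}$ is linear at infinitely many levels $n<0$. In the coordinates of these levels, $\alpha_{c^+}$ is linear and vanishes at $\pm1$, so it is zero. By (\ref{eq1}), $v_c''$ is uniformly bounded on $U_{n,c}(I)$. Returning to a fixed coordinate and letting $n\to-\infty$, we get $v_c''=0$, which is absurd. So all the fields are linear. At each level they vanish at $1$, hence they are zero, and (\ref{eq1}) gives $w_n=0$.
\end{proof}

Passing from the absence of bounded orbits to uniform estimates is a classical idea (compare \cite{M}). Below, $R$ is the extension given by lemma \ref{op} and norms are those of $\mathcal{B}$.

\begin{lem}\label{half}
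There are $k$, $r$ and $C$ with the following property. Let $x_n,y_n\in\mathcal{B}$, $|n|\le k$, be within distance $r$ of the maps $f_n$ of a tower. Give $x$ and $y$ the same criticalities, within $r$ of those of the tower. Then
$$\|x_0-y_0\|\le\frac12\max_{|n|\le k}\|x_n-y_n\|+C\max_{-k\le n<k}\|(x_{n+1}-Rx_n)-(y_{n+1}-Ry_n)\| .$$
In particular, two towers with the same combinatorics and criticalities which are $r$-close at every level are equal.
\end{lem}

\begin{proof}
Otherwise take counterexamples with $k=C=1/r\to\infty$, and put
$$w_n=(x_n-y_n)/\max_{|j|\le k}\|x_j-y_j\|.$$
Then $\|w_n\|\le1$, $\|w_0\|\ge1/2$ and $w_{n+1}=DR(f_n)w_n+o(1)$. We may assume that the towers converge. Since $DR$ is compact, a subsequence of each $w_n$ converges in norm. The limit contradicts lemma \ref{rig}.
\end{proof}

\begin{lem}[Closing and continuation]\label{close}
\begin{enumerate}
\item Let $x_n$ be a periodic sequence, with periodic types and criticalities, whose blocks of length $2k+1$ are $r/2$-close to blocks of towers with the same data. If $\epsilon=\max\|x_{n+1}-Rx_n\|$ is small enough, then $x$ is $O(\epsilon)$-close to a periodic tower.
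\item Replace each criticality $\ell$ by $(1-s)\ell+2s\lceil\ell/2\rceil$, $0\le s\le1$. Every periodic tower continues to a path of periodic towers with the same combinatorics. This path is Lipschitz in $s$, uniformly in the level.
\end{enumerate}
The constants do not depend on the period.
\end{lem}

\begin{proof}
Include the path in the compact set of admissible vectors. Consider the map $x\mapsto(x_{n+1}-Rx_n)_n$ on sequences of a given period, with the supremum norm. Its derivative is an isomorphism minus a compact operator. By lemma \ref{half} this derivative is bounded below by $1/2C$. So it is invertible, with inverse of norm at most $2C$. The second derivatives are uniformly bounded. A zero of this map is a periodic point of renormalization, so it is a tower by lemma \ref{rb}. Now (1) follows from the inverse function theorem. The implicit function theorem gives (2) on $s$-intervals of definite length, hence on $[0,1]$.
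\end{proof}

\begin{lem}\label{even}
Suppose that the criticalities are admissible and all even. Then two towers with the same combinatorics and criticalities are equal.
\end{lem}

\begin{proof}
Call the towers $f$ and $g$, and take a limit of the pairs $(f_n,g_n)$ along a sequence $n\to-\infty$. The limit maps are analytic, with even criticalities and bounded combinatorics. By the complex bounds \cite[Theorem 1]{Sm1}, all their deep renormalizations have polynomial-like extensions. After shrinking the domains, such extensions persist under perturbation. So, along a sequence $n\to-\infty$, the maps $f_n$ and $g_n$ have polynomial-like extensions which converge together with their domains.

By bounded geometry \cite[Section 3]{Sm1}, the conjugacies between the postcritical sets are uniformly quasisymmetric. Sullivan's pullback argument \cite[Section VI.4]{MS} gives real symmetric $K$-quasiconformal conjugacies between $f_n$ and $g_n$ on definite neighborhoods of $I$, with $K$ independent of $n$. Pass to a limit as $n\to-\infty$. We get $K$-quasiconformal maps $h$ of the source and target planes which conjugate the power maps. They also conjugate each $U_{j,c}$ on all of $\HH$. Indeed, a compact subset of $\HH$ lies in a Poincar\'e neighborhood of the interval of level $j$, and its pullbacks along the cycle are small at level $n$ when $n\ll j$.

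For $0\le s\le1$, let $h_s$ be the normalized solutions of the Beltrami equation with coefficient $s\,\bar\partial h/\partial h$. Conjugation by $h_s$ preserves the power maps and the univalence of the $U_{j,c}$. It gives a path from $f$ to $g$ of towers with the same combinatorics, for some $\delta$ which depends on $K$. The dilatation of $h_s\circ h_{s'}^{-1}$ tends to $1$ as $s-s'\to0$, so this path is continuous uniformly in the level. By lemma \ref{half}, applied with this $\delta$, it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{univ}]
Let $F_n$ and $G_n$ be the approximations of $R^nf$ and $R^ng$ given by lemma \ref{rb}. Every limit of shifts of $(F_n)$ is a tower. So $RF_n$ is defined for large $n$, and $RF_n-F_{n+1}$ is exponentially small on $I$. This difference is bounded on the disc of radius $1+2\eta$. By the two constants theorem it is exponentially small in $\mathcal{B}$. The same holds for $(G_n)$.

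Let $x$ and $y$ be limits of shifts of $(F_n)$ and $(G_n)$ along the same times $n_i$, which we take very sparse. They are towers with the same combinatorics and criticalities. Repeat periodically the block of $(F_n)$ between $n_i$ and $n_{i+1}$. By lemma \ref{close}(1) we obtain periodic towers which converge to $x$. In the same way we obtain periodic towers which converge to $y$.

Continue these periodic towers by lemma \ref{close}(2), and apply the Arzel\`a--Ascoli theorem. We get paths of towers $x(s)$ and $y(s)$, starting at $x$ and $y$, which are Lipschitz uniformly in the level. For each $s$ they have the same combinatorics and criticalities. The set of $s$ with $x(s)=y(s)$ is closed. It is open by lemma \ref{half}, and it contains $1$ by lemma \ref{even}. Hence $x=y$.

It follows that $d_N=\sup_{n\ge N}\|F_n-G_n\|$ tends to zero. For large $N$, lemma \ref{half} gives
$$d_{N+k}\le\tfrac12d_N+C\lambda^N$$
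with some $\lambda<1$. So $d_N$ decays exponentially, and the theorem follows from lemma \ref{rb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp}]
Two periodic orbits with the same data are asymptotic by Theorem \ref{univ}, so they are equal. By lemma \ref{rb}, a periodic orbit is a tower. The derivative of $R$ over one period is compact, so its nonzero spectrum consists of eigenvalues. An eigenvalue of modulus one would give, on taking real or imaginary parts, a nonzero bounded tangent orbit. Lemma \ref{rig} excludes this.
\end{proof}

\end{document}
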